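\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calZ}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\title[Triviality of the four-dimensional XY model]{Triviality of the XY and two-component $|\varphi|^4$ models in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
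We study the nearest-neighbor XY and two-component $|\varphi|^4$ models on $\Z^4$, at and above the critical temperature. We prove that their scaling limits are Gaussian and that the renormalized coupling constant vanishes as the correlation length diverges. Both statements are uniform in the bare parameters.
\end{abstract}

\maketitle

\section{Introduction and results}

Attach a spin $\varphi_x=(\varphi^1_x,\varphi^2_x)\in\R^2$ to each vertex of $\Z^4$, and let neighboring spins interact through
\[
\mathcal H=-\sum_{\{x,y\}:\,x\sim y}\varphi_x\cdot\varphi_y .
\]
The temperature has been absorbed into the single-spin measure, for which we allow two choices:
\begin{itemize}
\item the \emph{XY model}: the uniform measure on the circle $|\varphi|^2=\beta$, with $\beta>0$;
\item the \emph{$|\varphi|^4$ model}: the measure $e^{-\lambda|\varphi|^4-a|\varphi|^2}\dd\varphi$, with $\lambda>0$ and $a\in\R$.
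\end{itemize}
After a rescaling of the field, the second family contains the standard lattice regularization of the complex scalar field with quartic interaction, for every lattice spacing and every choice of mass, coupling and field-strength renormalization.

We write $\bk{\cdot}$ for the infinite-volume limit of the states with free boundary condition; its moments exist in the regime considered below by Ginibre's inequality~\cite{Gin}. For $x\in\Z^4$, let $|x|$ be the supremum norm, let $\Lambda_R=\{x:|x|\le R\}$, and set
\[
G(x)=\bk{\varphi^1_0\varphi^1_x},\qquad \chi_R=\sum_{x\in\Lambda_R}G(x),\qquad \chi=\sum_{x\in\Z^4}G(x).
\]
A model is \emph{subcritical} if $\chi<\infty$. The critical values are $\beta_{\rm c}=\sup\{\beta:\chi<\infty\}$ and $a_{\rm c}(\lambda)=\inf\{a:\chi<\infty\}$. Let $\calM$ be the set of all XY models with $\beta\le\beta_{\rm c}$ and all $|\varphi|^4$ models with $a\ge a_{\rm c}(\lambda)$.

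\medskip
Our subject is the law of the field at large scales. For $f\in C_c(\R^4,\R^2)$ and an integer $L\ge1$, put
\[
\Phi_L(f)=\frac1{\sqrt{\Sigma_L}}\sum_x f(x/L)\cdot\varphi_x,\qquad \Sigma_L=\sum_{x,y\in\Lambda_L}G(y-x).
\]
A scaling limit is a limit in law of $\Phi_L$ along a sequence $L\to\infty$, where the model may vary with $L$. The family of models is called \emph{trivial} if all such limits are Gaussian. For a subcritical model, the traditional measure of the interaction that survives at large scales is the renormalized coupling constant
\[
g_{\rm ren}=\frac{1}{\chi^2\xi^4}\sum_{x,y,w}|u_4(0,x,y,w)|,\qquad \xi^2=\frac1\chi\sum_x|x|^2G(x),
\]
where $u_4$ is the fourth joint cumulant of $\varphi^1$.

\subsection*{One component}
For real-valued spins, the question has been answered.
\begin{theorem}[\cite{ADC}]\label{thm:ADC}
For the nearest-neighbor Ising and $\varphi^4$ models on $\Z^4$, the scaling limits taken at the critical point, or from its high-temperature side, are Gaussian.
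\end{theorem}
Triviality in dimensions $d>4$ was proved in 1982 by Aizenman~\cite{Aiz} and by Fr\"ohlich~\cite{Fro}. Their tree-diagram bounds give only $g_{\rm ren}=O(1)$ when $d=4$. The refinements of Aizenman and Graham~\cite{AG} and of Arag\~ao de Carvalho, Caracciolo and Fr\"ohlich~\cite{ACF} give triviality in $d=4$ under the assumption that mean-field behavior receives unbounded corrections. Aizenman and Duminil-Copin~\cite{ADC} obtained the unconditional result, with a logarithmic rate, by a multiscale analysis of random currents.

\subsection*{Two components}
The results of~\cite{Fro,ACF} also cover two-component spins. In $d=4$, the renormalization group applies when $\lambda$ is small: see~\cite{GK,FMRS} for one component, and Bauerschmidt, Brydges and Slade~\cite{BBS} for any number of components. The proof of Theorem~\ref{thm:ADC}, on the other hand, relies on the switching lemma for Ising currents, both to produce intersections and to decouple scales. To our knowledge, triviality in four dimensions has remained open for the XY model, and for the two-component $|\varphi|^4$ model outside the weak-coupling regime.

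\medskip
We settle both cases.
\begin{theorem}\label{thm:main}
For every $f\in C_c(\R^4,\R^2)$,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\ \sup_{\calM}\ \Bigl|\bigl\langle e^{\Phi_L(f)}\bigr\rangle-e^{\frac12\bk{\Phi_L(f)^2}}\Bigr|=0,
\end{equation}
and $\bk{\Phi_L(f)^2}$ is bounded uniformly in $L$ and over $\calM$. In particular, every scaling limit of models in $\calM$ is Gaussian. Moreover, $g_{\rm ren}\to0$ along every sequence of subcritical models with $\xi\to\infty$.
\end{theorem}

\begin{remark}
The proof uses no random currents and no mixing estimate. It only needs Proposition~\ref{pro:BFS} and Lemma~\ref{lem:G}. These also hold for the Ising and one-component $\varphi^4$ models, so we obtain a new proof of Theorem~\ref{thm:ADC} as well, although without a rate.
\end{remark}

\subsection*{Heuristics and scheme of the proof}
Our reduction to a non-intersection estimate parallels the idea with which Ott and Velenik~\cite{OV} determined the decay of even-even correlations in the subcritical Ising model. They compare two interacting paths with two paths sampled in \emph{independent} copies of the system and coupled only by non-intersection. The comparison goes both ways: one path in the presence of others is dominated by a path on its own~\cite[Lemma~2.2]{OV}, and two disjoint objects weigh at least the product of their weights~\cite[Lemma~2.5]{OV}. What remains is a non-intersection probability, which vanishes logarithmically in the marginal dimension.

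For two-component spins, the analogous inequalities are classical properties of the walks of Brydges, Fr\"ohlich and Spencer~\cite{BFS}. They reduce Theorem~\ref{thm:main} to the following assertion: if two long independent walks pass through the origin, then the future of the first one is unlikely to avoid the second one. In~\cite{OV}, the non-intersection probability is computed using Ornstein--Zernike theory, which is not available at the critical point. Our observation is that, \emph{if the assertion fails}, non-intersection is so frequent that the two inequalities can replace the Markov property. Walks can then be cut and glued at a bounded cost.

Suppose therefore that it fails, and pass to a stationary limit of the walks. We glue disjoint pieces in three ways.
\begin{itemize}
\item Gluing two futures that avoid each other produces an admissible two-sided walk. By stationarity, a third walk that eventually avoids one half of it eventually avoids the other half. Hence \emph{three} independent walks can avoid one another.
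\item Let $h(x)$ be the weight of the walks from $x$ to the vicinity of the origin that avoid the first two. Gluing one such walk in front of each of the two futures produces a pair of walks started at $x$, whose last intersection is near the origin. A pair has only one last intersection, so $\sum_xh(x)^2<\infty$. The occupation density $\rho$ of the third walk, restricted to the avoidance event, is at most $Ch$. Thus $\rho\in\ell^2$.
\item Gluing a short walk in front of a long one shows that a walk that is easy to avoid cannot leave a ball quickly. This leads to
\[
\Bigl(\sum_{x\in\Lambda_R}\rho(x)\Bigr)\Bigl(\sum_{x\in\Lambda_R}\frac{\rho(x)}{(1+|x|)^2}\Bigr)\ge cR^2 ,
\]
which no function in $\ell^2(\Z^4)$ satisfies for all large $R$.
\end{itemize}

Several tools are borrowed. Last-intersection decompositions come from the theory of simple random walk~\cite{Law}, and were applied to spin systems in~\cite{ACF,AG}. The first-hit argument of Section~\ref{sec:LB} is a localized version of the one behind the susceptibility bound of~\cite{AG}. The way it forces a square sum to diverge resembles the proof by Duminil-Copin and Panis~\cite{DP} that the critical Ising bubble diagram is infinite. We also use mass transport~\cite{BLPS}, which Halberstam and Hutchcroft~\cite{HH} applied to another intersection problem in $\Z^4$.

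\subsection*{Open problems}
\subsubsection*{Rate of convergence.}
Our argument is by contradiction and gives no rate. For fixed $\lambda$, one expects $g_{\rm ren}$ to be of order $1/\log\xi$.

\subsubsection*{More components.}
The restriction to two components comes from the inequalities of Ginibre and of Messager and Miracle-Sol\'e. The case of four components, relevant to the Higgs field, would be of particular interest.

\subsubsection*{Low temperatures.}
We do not treat limits taken from the region $\beta>\beta_{\rm c}$, or in an external field.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Notations, conventions}
\begin{itemize}
\item The constants $c,C\in(0,\infty)$ may change at each occurrence and never depend on the model, except that from Section~\ref{sec:limit} on they may depend on the fixed sequence of models chosen there. Subscripts indicate further dependences.
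\item We set $\Gamma(x)=(1+|x|)^{-2}$ and $\bar G(x)=\I_{\{x=0\}}+\sum_{v\sim0}G(x-v)$.
\item A \emph{walk} is a nonempty nearest-neighbor sequence of vertices. We write $\omega:x\to y$ if it starts at $x$ and ends at $y$, and $\omega[i,j]$ for its part between times $i$ and $j$. In set operations, a walk is identified with the set of its vertices.
\item If $\omega$ ends at a neighbor of the first vertex of $\omega'$, their concatenation is $\omega\sqcup\omega'$.
\end{itemize}
Models are subcritical unless stated otherwise. We will use the following bounds, established in Appendix~\ref{app}.

\begin{lemma}\label{lem:G}
For all $x\ne0$ and all integers $1\le R\le R'$, we have $G(0)\le C$ and
\[
G(x)\le C\,\frac{\chi_{|x|}}{|x|^4}\le C\,\Gamma(x),\qquad \frac{\chi_{R'}}{R'^2}\le C\,\frac{1+\chi_R}{R^2}.
\]
\end{lemma}

\subsection{The random-walk representation}
The next statement collects results from~\cite{BFS,Fro}; see also~\cite{FFS}.

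\begin{proposition}\label{pro:BFS}
There are translation-invariant weights $z(\omega^1,\dots,\omega^k)\ge0$ on finite families of finite walks, depending only on the total number of visits to each vertex, with the following properties.
\begin{enumerate}[label={\rm(W\arabic*)}]
\item\label{W1} Summing over the pairings $\{i_1,j_1\},\dots,\{i_k,j_k\}$ of $\{1,\dots,2k\}$,
\[
\Bigl\langle\prod_{i=1}^{2k}\varphi^{\alpha_i}_{x_i}\Bigr\rangle=\sum_{\text{\rm pairings}}\ \prod_{l=1}^k\delta_{\alpha_{i_l}\alpha_{j_l}}\sum_{\substack{\omega^l:x_{i_l}\to x_{j_l}\\ l=1,\dots,k}}z(\omega^1,\dots,\omega^k).
\]
In particular, $G(y-x)=\sum_{\omega:x\to y}z(\omega)$.
\item\label{W2} $\sum_{\omega:x\to y}z(\omega^1,\dots,\omega^k,\omega)\le z(\omega^1,\dots,\omega^k)\,G(y-x)$.
\item\label{W3} If $\omega^1,\dots,\omega^k$ are pairwise disjoint, then $z(\omega^1,\dots,\omega^k)\ge\prod_lz(\omega^l)$.
\end{enumerate}
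\end{proposition}

\begin{proof}
We recall the argument. Consider the $|\varphi|^4$ model in a finite set $\Lambda$. For $t\in[0,\infty)^\Lambda$, replace $|\varphi_v|^2$ by $|\varphi_v|^2+2t_v$ in the single-spin density at $v$. This multiplies the partition function by a factor $\calZ(t)$, and the new state $\bk{\cdot}_t$ is a $|\varphi|^4$ state with $a$ replaced by $a+4\lambda t_v$. The integration by parts formula of~\cite{BFS} gives~\ref{W1} with
\[
z_\Lambda(\omega^1,\dots,\omega^k)=\int\calZ(t)\prod_{v:\,n_v\ge1}\frac{t_v^{n_v-1}}{(n_v-1)!}\,\dd t_v ,
\]
where $n_v$ is the number of visits to $v$, and $t_v=0$ if $n_v=0$.

By Ginibre's inequality, any two of the variables $\varphi_x\cdot\varphi_y$, including those with $x=y$, have nonnegative covariance under $\bk{\cdot}_t$. This has three consequences. First, $\bk{\varphi^1_x\varphi^1_y}_t\le G(y-x)$, which gives~\ref{W2}. Second, $\partial_{t_u}\partial_{t_v}\log\calZ\ge0$ for $u\neq v$, so $\calZ(t+t')\ge\calZ(t)\calZ(t')$ when $t$ and $t'$ have disjoint supports; this gives~\ref{W3}. Third, $z_\Lambda$ decreases when couplings are added. It is thus decreasing in $\Lambda$, and is at most $\prod_v\bk{|\varphi|^{2n_v}}_0/(2^{n_v}n_v!)$, where $\bk{\cdot}_0$ is the single-spin expectation.

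This last bound decays faster than exponentially in the total length, for fixed $\Lambda$. It allows us to pass to the XY model by dominated convergence, taking $a=-2\lambda\beta$ and $\lambda\to\infty$ along a subsequence. Finally, let $z=\lim_{\Lambda\uparrow\Z^4}z_\Lambda$. By~\ref{W2}, the families in~\ref{W1} that reach distance $r$ weigh at most $C_k\sum_i\sum_{|u|=r}\bar G(u-x_i)$. This tends to $0$ uniformly in $\Lambda$, because $\chi<\infty$. So all three properties pass to the limit.
\end{proof}

Note that $z$ is invariant under reversal and that $z(\omega\sqcup\omega')=z(\omega,\omega')$. Applying~\ref{W2} twice gives, for any $\gamma:u\to v$,
\begin{equation}\label{eq:cut}
\sum_{\gamma^-,\gamma^+:\ \gamma^-\sqcup\gamma\sqcup\gamma^+:\,x\to y}z(\gamma^-\sqcup\gamma\sqcup\gamma^+)\le\bar G(u-x)\,z(\gamma)\,\bar G(y-v),
\end{equation}
where $\gamma^\pm$ may be empty.

Let $\zeta\le G(0)\le C$ be the weight of a walk consisting of a single vertex. By~\ref{W2}, $G\le\zeta\bar G$. Iterating this inequality shows that
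\begin{equation}\label{eq:zeta}
\zeta\le\tfrac1{16}\quad\Longrightarrow\quad \zeta\le\chi\le2\zeta\ \text{ and }\ G(x)\le2\zeta\,2^{-|x|}.
\end{equation}
Thus $\zeta>1/16$ whenever $\chi$ or $\xi$ is large.

\subsection{Reduction to a non-intersection estimate}
A \emph{rooted walk} is a walk indexed by an interval of $\Z$ containing $0$, with $\omega_0=0$. Let $E_M$ be the sum of $z(\omega)z(\omega')$ over all pairs of finite rooted walks whose four endpoints lie in $\Lambda_M$ and which satisfy
\begin{equation}\label{eq:escape}
\omega_i\notin\omega'\quad\text{for all }i\ge1 .
\end{equation}
By~\eqref{eq:cut} and Lemma~\ref{lem:G}, $E_M\le C(1+\chi_M)^4\le CM^8$. The core of the paper is the following improvement.

\begin{proposition}\label{pro:key}
As $M\to\infty$, $E_M/M^8\to0$ uniformly over all subcritical models.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{pro:key}]
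Let $I_L$ be the sum of $z(\omega)z(\omega')$ over all intersecting pairs of walks with endpoints in $\Lambda_L$. We first show that
\begin{equation}\label{eq:IL}
I_L/\Sigma_L^2\to0\quad\text{uniformly over subcritical models.}
\end{equation}
Put $\psi(u)=\sum_{x\in\Lambda_L}\bar G(u-x)$. By~\eqref{eq:cut}, the pairs that meet at $u$ contribute at most $\zeta^2\psi(u)^4$. If $\zeta\le1/16$, then~\eqref{eq:zeta} gives $I_L\le16\zeta^2|\Lambda_L|$, while $\Sigma_L\ge\zeta|\Lambda_L|$. So we may assume that $\zeta>1/16$. Lemma~\ref{lem:G} then yields
\[
\psi(u)\le C\chi_L(1+|u|/L)^{-2},\qquad \Sigma_L\ge cL^4\chi_L .
\]
Hence $I_L\le C\chi_L^4L^4$, and the pairs that meet outside $\Lambda_{KL}$ contribute at most $C\chi_L^4L^4K^{-4}$, for any integer $K\ge1$. For each remaining pair, root $\omega$ at its last visit to $\omega'$, root $\omega'$ at a visit to the same vertex, and translate this vertex to the origin. The result is a pair counted in $E_{(K+1)L}$, and each such pair arises at most $|\Lambda_{KL}|$ times. Writing $b=\chi_L/L^2\le C$, we obtain
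\[
\frac{I_L}{\Sigma_L^2}\le C\min\Bigl\{b^2,\ K^{-4}+\frac{K^4E_{(K+1)L}}{b^2L^8}\Bigr\}.
\]
Use the first bound when $b$ is small and the second one, with $K$ large, otherwise. This proves~\eqref{eq:IL}.

Now consider the sum over walks attached to one pairing in~\ref{W1}. By~\ref{W2}, it is at most $\prod_lG(x_{j_l}-x_{i_l})$. By~\ref{W3}, it is at least the sum of $\prod_lz(\omega^l)$ over disjoint families. It therefore differs from the Wick term by at most the sum of $\prod_lz(\omega^l)$ over the families in which two walks intersect. Let $f$ be supported in $[-r,r]^4$, with $r\ge1$ an integer. Covering $\Lambda_{rL}$ by $r^4$ translates of $\Lambda_L$ gives $\Sigma_{rL}\le r^8\Sigma_L$. Hence $\bk{\Phi_L(f)^2}\le r^8\|f\|_\infty^2$, and
\[
\bigl|\bk{\Phi_L(f)^{2k}}-(2k-1)!!\,\bk{\Phi_L(f)^2}^k\bigr|\le(2k-1)!!\,k^2\bigl(r^8\|f\|_\infty^2\bigr)^k\,\sup\frac{I_{rL}}{\Sigma_{rL}^2},
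\]
where the supremum is over subcritical models. This bound extends to critical models. Indeed, moments are finite linear combinations of expectations that, by Ginibre's inequality, increase with the volume and with $\beta$ or $-a$; they are therefore continuous from the subcritical side. Odd moments vanish, so dividing by $(2k)!$ and summing over $k$ gives~\eqref{eq:main}.

It remains to treat $g_{\rm ren}$. The case $k=2$ of the above comparison and the same rooting give $\sum_{x,y,w}|u_4(0,x,y,w)|\le3E_\infty$, where $E_\infty$ has no constraint on the endpoints. For large $\xi$ we have $\chi\ge1/16$, so \eqref{eq:cut} and Chebyshev's inequality give
\[
E_\infty\le C\chi^4,\qquad E_\infty-E_M\le C\chi^4\xi^2/M^2,\qquad \chi\le2\chi_{\lceil2\xi\rceil}\le C\xi^2 .
\]
With $b=\chi/\xi^2$ and $M=\lceil K\xi\rceil$, it follows that
\[
g_{\rm ren}\le C\min\bigl\{b^2,\ K^{-2}+E_M/(b^2\xi^8)\bigr\},
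\]
and we conclude as before.
\end{proof}

\subsection{Stationary walks}\label{sec:limit}
For the rest of the proof, we assume that Proposition~\ref{pro:key} is false. There is then a sequence of subcritical models, indexed by $n$, and integers $M=M_n\to\infty$ such that $E_M\ge cM^8$. Since $E_M\le C(1+\chi_M)^4$, we have $\chi_M\ge cM^2$ for large $n$. By~\eqref{eq:zeta} and Lemma~\ref{lem:G}, these models satisfy
\begin{equation}\label{eq:chi}
\zeta>\tfrac1{16},\qquad cR^2\le\chi_R\le CR^2\quad(1\le R\le2M).
\end{equation}

Let $\nu_n$ be the measure that gives mass $M^{-4}z_n(\omega)$ to each finite rooted walk with endpoints in $\Lambda_M$. Let $\pi_n$ be the restriction of $\nu_n\otimes\nu_n$ to the event~\eqref{eq:escape}. The mass of $\nu_n$ is at most $C$, and that of $\pi_n$ is at least $c$.

The space of finite or infinite rooted walks is compact for the topology of convergence on bounded time intervals. Along a subsequence, we thus have $\nu_n\to\nu$ and $\pi_n\to\pi$ weakly, and $z_n\to z$ and $G_n\to G$ pointwise. From now on, $z$, $G$ and $\chi_R$ refer to these limits. We keep track of $\pi$ because it remembers that~\eqref{eq:escape} held on all scales before the limit was taken.

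Define the shifts by $(\theta_k\omega)_i=\omega_{k+i}-\omega_k$. For two rooted walks, let $\eta=\eta(\omega,\omega')$ be obtained by gluing their futures:
\[
\eta_i=\omega_i\quad(i\ge1),\qquad \eta_i=\omega'_{-i}\quad(i\le0).
\]

\begin{lemma}\label{lem:limit}
The limiting objects have the following properties.
\begin{enumerate}[label={\rm(P\arabic*)}]
\item\label{P1} $G(x)=\sum_{\gamma:0\to x}z(\gamma)\le C\Gamma(x)$, $\chi_R\ge cR^2$ for all $R\ge1$, and~\ref{W2} holds.
\item\label{P2} The measure $\nu$ is finite, shift-invariant and carried by bi-infinite walks. For every $k$-step walk $\gamma$ from $0$, $\nu(\omega[0,k]=\gamma)\le Cz(\gamma)$. Consequently,
\begin{equation}\label{eq:occ}
\int\#\{i\in\Z:\omega_i=x\}\,\dd\nu\le C\Gamma(x).
\end{equation}
\item\label{P3} For every $R$, $\lim_{k\to\infty}\sup_n\nu_n(\omega_i\in\Lambda_R\text{ for some }i\ge k)=0$.
\item\label{P4} The measure $\pi$ is nonzero, satisfies $\pi\le\nu\otimes\nu$, and is carried by~\eqref{eq:escape}. Its image under $\eta$ is at most $C\nu$.
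\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that the total $z_n$-weight of the walks from $0$ to $\Lambda_R$ with at least $k$ steps tends to $0$ as $k\to\infty$, uniformly in $n$. Let $r\ge2R+2$. By~\eqref{eq:cut}, those that reach distance $r$ weigh at most $C_R\sum_{|u|=r}\Gamma(u)^2\le C_R/r$. The others visit $\Lambda_r$ at least $k$ times, so by~\eqref{eq:cut} they weigh at most $C_{R,r}/k$. This proves the claim. Together with~\eqref{eq:chi} and Fatou's lemma, it gives~\ref{P1}.

By~\eqref{eq:cut}, $\nu_n(\omega[0,k]=\gamma)\le Cz_n(\gamma)$. Combined with the claim, this gives~\ref{P3}. The walks that begin or end within $k$ steps of the root have mass at most $C_kM^{-2}$. Moving the root by one step preserves the weight. It can affect the endpoint constraint only if an endpoint lies in $\Lambda_{M+1}\setminus\Lambda_{M-1}$, and such walks have mass at most $C/M$. This proves~\ref{P2}; negative times in~\eqref{eq:occ} are handled by shift invariance.

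The first part of~\ref{P4} holds because~\eqref{eq:escape} is a closed condition. For the second part, let $\alpha$ be the part of $\omega$ from time $1$ on, and $\alpha'$ the part of $\omega'$ from time $0$ on. Pairs with $\alpha$ empty have vanishing mass. Under $\pi_n$, the walks $\alpha$ and $\alpha'$ are disjoint. Summing over the two pasts with~\ref{W2}, and then using~\ref{W3}, the mass of a given $(\alpha,\alpha')$ is at most
\[
CM^{-4}z_n(\alpha)z_n(\alpha')\le CM^{-4}z_n(\eta)=C\nu_n(\{\eta\}).
\]
The rooted walk $\eta$ determines $(\alpha,\alpha')$ and depends continuously on $(\omega,\omega')$, so the bound passes to the limit.
\end{proof}

By~\ref{P3}, an event determined by the times $i\ge0$ at which the walks visit each vertex of a fixed finite set can be approximated by cylinder events, uniformly in $n$. The masses of such events under $\nu_n$ and $\pi_n$ therefore converge to their masses under $\nu$ and $\pi$.

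\begin{lemma}\label{lem:MT}
For $\nu\otimes\nu$-almost every $(\omega,\omega')$, if $\{i:\omega_i\in\omega'\}$ is bounded above, then $\omega\cap\omega'$ is finite.
\end{lemma}

\begin{proof}
Let $J=\{(i,j)\in\Z^2:\omega_i=\omega'_j\}$, and let $\mathcal L_{i,j}$ be the event that $(i,j)$ is the lexicographically largest element of $J$. By~\eqref{eq:occ}, each vertex is visited finitely often, so the hypothesis implies that one of these disjoint events occurs. The map $(\theta_i,\theta_j)$ preserves $\nu\otimes\nu$ and sends $\mathcal L_{i,j}$ onto $\mathcal L_{0,0}\cap\{(-i,-j)\in J\}$. Hence
\[
\int_{\mathcal L_{0,0}}|J|\ \dd(\nu\otimes\nu)=\sum_{i,j}(\nu\otimes\nu)(\mathcal L_{i,j})<\infty .
\]
So $J$ is finite almost everywhere on $\mathcal L_{0,0}$ and, by shifting, on every $\mathcal L_{i,j}$.
\end{proof}

We can now pass from two walks to three.

\begin{lemma}\label{lem:three}
The set of triples $(\omega,\omega',\omega'')$ for which $\eta(\omega,\omega')\cap\omega''$ is finite has positive $\pi\otimes\nu$-measure.
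\end{lemma}

\begin{proof}
Let $\calF$ be the set of pairs of walks with finite intersection. By~\ref{P4} and Lemma~\ref{lem:MT}, $\pi\le\I_\calF\,(\nu\otimes\nu)$. By Fubini's theorem, $\nu\{\omega'':(\omega,\omega'')\in\calF\}>0$ for $\pi$-almost every $(\omega,\omega')$. So the event $\{(\omega,\omega'')\in\calF\}$ has positive $\pi\otimes\nu$-measure.

On this event, $\{i:\eta_i\in\omega''\}$ is bounded above, because $\eta$ and $\omega$ have the same future and each vertex is visited finitely often. By~\ref{P4}, the image of $\pi\otimes\nu$ under $(\eta,\omega'')$ is at most $C\,\nu\otimes\nu$. We may therefore apply Lemma~\ref{lem:MT} to $(\eta,\omega'')$.
\end{proof}

For a measurable set $\calA$ of rooted walks, define
\[
\rho_\calA(x)=\int_\calA\#\{i\ge0:\omega_i=x\}\,\dd\nu .
\]
The next two subsections give incompatible bounds on $\sum_x\rho_\calA(x)^2$.

\subsection{Proof of the upper bound}

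\begin{lemma}\label{lem:UB}
There exists $\calA$ with $\nu(\calA)>0$ and $\sum_x\rho_\calA(x)^2<\infty$.
\end{lemma}

\begin{proof}
Fix an integer $K$, and let $\partial\Lambda_K$ be the set of vertices outside $\Lambda_K$ that have a neighbor in $\Lambda_K$. For $w\in\partial\Lambda_K$, let $h_w(x)=h_w(x;\omega,\omega')$ be the total $z$-weight of the walks $\gamma:x\to w$ that avoid $\Lambda_K\cup\eta(\omega,\omega')$. We claim that
\begin{equation}\label{eq:h2}
\int\sum_xh_w(x)^2\,\dd\pi<\infty .
\end{equation}

We work first in the $n$th model. Let $\alpha$ and $\alpha'$ be the parts of $\omega$ and $\omega'$ strictly after their last visits to $\Lambda_K$. Pairs for which one of them is empty have mass at most $C_KM^{-2}$, and we discard them. Under $\pi_n$, the walks $\alpha$ and $\alpha'$ are disjoint, start in $\partial\Lambda_K$, avoid $\Lambda_K$ and end in $\Lambda_M$. By~\ref{W2} and~\eqref{eq:cut}, a given pair $(\alpha,\alpha')$ has mass at most $C_KM^{-4}z_n(\alpha)z_n(\alpha')$.

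Consider such a pair, a vertex $x\in\Lambda_M$, and two walks $\gamma,\gamma':x\to w$ that avoid $\Lambda_K\cup\alpha\cup\alpha'$. By a fixed rule, choose self-avoiding walks $\kappa,\kappa'$ in $\Lambda_K$ such that
\[
\Omega=\gamma\sqcup\kappa\sqcup\alpha,\qquad\Omega'=\gamma'\sqcup\kappa'\sqcup\alpha'
\]
are defined. Apply~\ref{W3}, treating each vertex of $\kappa$ as a separate walk. Since $\zeta>1/16$, we get $z_n(\Omega)\ge c_Kz_n(\gamma)z_n(\alpha)$, and similarly for $\Omega'$.

Both $\Omega$ and $\Omega'$ visit $w$, while $\alpha$ is disjoint from $\Omega'$. The last visit of $\Omega$ to $\Omega'$ therefore takes place in $\Lambda_{K+1}$. Now translate both walks by $-x$, so that they start at $0$ and end in $\Lambda_{2M}$. In the translated pair, the position of this last visit determines $x$ up to $|\Lambda_{K+1}|$ choices. Once $x$ is known, $\gamma,\gamma',\alpha,\alpha'$ are determined by the first and last visits to $\Lambda_K$. Hence
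\[
\sum_{\alpha,\alpha'}\ \sum_{x\in\Lambda_M}\ \sum_{\gamma,\gamma'}z_n(\alpha)z_n(\alpha')z_n(\gamma)z_n(\gamma')\le C_K\Bigl(\sum_{y\in\Lambda_{2M}}G_n(y)\Bigr)^2\le C_KM^4 .
\]
Since $\alpha\cup\alpha'\subset\eta$, it follows that, for any fixed finite family of triples $(x,\gamma,\gamma')$ with $\gamma,\gamma':x\to w$,
\[
\sum_{x,\gamma,\gamma'}z_n(\gamma)z_n(\gamma')\,\pi_n\bigl(\gamma\text{ and }\gamma'\text{ avoid }\Lambda_K\cup\eta\bigr)\le C_K+o(1).
\]
Let $n\to\infty$, using~\ref{P3}, and then let the family increase. This proves~\eqref{eq:h2}.

By Lemma~\ref{lem:three}, we can choose $K$ and $k\ge1$ such that the following event has positive $\pi\otimes\nu$-measure:
\[
\omega''_k\in\partial\Lambda_K,\qquad\omega''[k,\infty)\text{ avoids }\Lambda_K\cup\eta(\omega,\omega').
\]
By Fubini's theorem and~\eqref{eq:h2}, there is a pair $(\omega,\omega')$ for which all the $h_w$ are square-summable and the set $\calA$ of such $\omega''$ has $\nu(\calA)>0$. Let $\omega''\in\calA$ visit $x$ at time $i\ge0$, with $|x|\ge k$. Then $i\ge k$, and the reversal of $\omega''[k,i]$ is one of the walks counted in $h_w(x)$, with $w=\omega''_k$. By~\ref{P2},
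\[
\rho_\calA(x)\le C\sum_{w\in\partial\Lambda_K}h_w(x)\qquad(|x|\ge k).
\]
The finitely many remaining values are finite by~\eqref{eq:occ}.
\end{proof}

\subsection{Proof of the lower bound}\label{sec:LB}
For a rooted walk $\omega$, put
\[
T_R(\omega)=\sum_{i\ge0}\I_{\{\omega_i\in\Lambda_R\}},\qquad U_R(\omega)=\sum_{i\ge0}\Gamma(\omega_i)\I_{\{\omega_i\in\Lambda_R\}} .
\]
Set $H(\omega,0)=1$. For $x\ne0$, let $H(\omega,x)$ be the total $z$-weight of the walks that start at $x$, end at a neighbor of $0$ and avoid $\omega[0,\infty)$. By~\ref{P1}, $H(\omega,x)\le C\Gamma(x)$.

\begin{lemma}\label{lem:junction}
For all $R\ge1$ and $s\ge1$,
\[
\int\I_{\{T_{2R}(\omega)\le s\}}\sum_{x\in\Lambda_R}H(\omega,x)\ \dd\nu\le Cs .
\]
\end{lemma}

\begin{proof}
The term $x=0$ contributes at most $C$. Take $n$ so large that $M\ge R$. By~\ref{W2}, the $\nu_n$-mass of the walks whose part from time $0$ on equals a given $\alpha$ is at most $CM^{-2}z_n(\alpha)$. Suppose that $T_{2R}(\alpha)\le s$, and let $\gamma$ go from $x\in\Lambda_R$ to a neighbor of $0$ while avoiding $\alpha$. Let $\Omega$ be the translate of $\gamma\sqcup\alpha$ by $-x$. It goes from $0$ to $\Lambda_{2M}$, and $z_n(\Omega)\ge z_n(\gamma)z_n(\alpha)$ by~\ref{W3}.

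At the time when its second piece begins, $\Omega$ is at $-x\in\Lambda_R$. From that time on, it visits $\Lambda_R$ at most $s$ times, since $x+\Lambda_R\subset\Lambda_{2R}$. The junction is thus one of the last $s$ visits of $\Omega$ to $\Lambda_R$, so each $\Omega$ arises from at most $s$ pairs $(\gamma,\alpha)$. Therefore
\[
M^{-2}\sum_{\gamma,\alpha}z_n(\gamma)z_n(\alpha)\le s\,M^{-2}\sum_{y\in\Lambda_{2M}}G_n(y)\le Cs .
\]
Restrict to finitely many $\gamma$, let $n\to\infty$ using~\ref{P3}, and then remove the restriction.
\end{proof}

\begin{lemma}\label{lem:LB}
If $\nu(\calA)>0$, then $\sum_x\rho_\calA(x)^2=\infty$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_\calA$ and $p=\nu(\calA)$; constants may now depend on $p$. Let $r\ge1$ be an integer and $R=Ar$, where the integer $A\ge2$ will be fixed below. Set
\[
s=\frac4p\sum_{x\in\Lambda_{5R}}\rho(x),\qquad m=\frac4p\sum_{x\in\Lambda_{5R}}\Gamma(x)\rho(x).
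\]
Note that $s\ge1$, since $\rho(0)\ge p$. The main task is to prove that
\begin{equation}\label{eq:ms}
ms\ge cr^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: a set of times with bounded potential.}
By Markov's inequality on $\calA$, the event $\calB=\{T_{5R}\le s,\ U_{5R}\le m\}$ has $\nu(\calB)\ge p/2$. Let
\[
V(\omega)=\sum_{j\in\Z}\I_\calB(\theta_j\omega)\,\Gamma(\omega_j)\I_{\{\omega_j\in\Lambda_{5R}\}} .
\]
By shift invariance, the terms $j$ and $-j$ have the same integral over $\calB$. Hence $\int_\calB V\dd\nu\le2\int_\calB U_{5R}\,\dd\nu\le2m\,\nu(\calB)$, and the event $\calB'=\calB\cap\{V\le4m\}$ has $\nu(\calB')\ge p/4$.

Call a time $j$ \emph{marked} if $\theta_j\omega\in\calB'$. We claim that, for every $\omega$,
\begin{equation}\label{eq:max}
\sum_{j\text{ marked}}\Gamma(\omega_j)\I_{\{\omega_j\in\Lambda_R\}}\le16m .
\end{equation}
If the sum is not empty, choose a marked time $j_*$ that minimizes $|\omega_{j_*}|$. Every $j$ contributing to the sum satisfies $|\omega_j-\omega_{j_*}|\le2|\omega_j|\le2R$, and hence $\Gamma(\omega_j)\le4\Gamma(\omega_j-\omega_{j_*})$. So the sum is at most $4V(\theta_{j_*}\omega)\le16m$.

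\smallskip\noindent\emph{Step 2: first-hit decomposition.}
Fix $\omega$. Every walk from $x$ to $0$ hits $\omega[0,\infty)$ for a first time, say at the vertex $\omega_i$. Before that time it avoids, in particular, $\omega[i,\infty)$. By~\ref{P1},
\[
G(x)\le\sum_{i\ge0}H(\theta_i\omega,x-\omega_i)\,G(\omega_i).
\]
Sum over $x\in\Lambda_r$ and integrate over $\calB'$. In the $i$th term, take $\theta_i\omega$ as the new variable and put $j=-i$. This gives
\begin{equation}\label{eq:hit}
cr^2\le\nu(\calB')\chi_r\le\int\sum_{\substack{j\le0\\ j\text{ marked}}}G(\omega_j)\sum_{x\in\omega_j+\Lambda_r}H(\omega,x)\ \dd\nu .
\end{equation}
If $|\omega_j|>R\ge2r$, the inner sum is at most $Cr^4\Gamma(\omega_j)$. By~\eqref{eq:occ}, these terms contribute at most
\[
Cr^4\sum_{|y|>R}\Gamma(y)^3\le Cr^4R^{-2}=CA^{-2}r^2 .
\]
We fix $A$, independently of $r$, so that this is at most half of the left-hand side of~\eqref{eq:hit}.

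In the remaining terms, $x\in\Lambda_{2R}$. Moreover, if some marked $j\le0$ has $|\omega_j|\le R$, then $T_{4R}(\omega)\le T_{5R}(\theta_j\omega)\le s$. By~\eqref{eq:max} and Lemma~\ref{lem:junction}, these terms contribute at most
\[
Cm\int\I_{\{T_{4R}(\omega)\le s\}}\sum_{x\in\Lambda_{2R}}H(\omega,x)\ \dd\nu\le Cms .
\]
This proves~\eqref{eq:ms}.

\smallskip\noindent\emph{Step 3: summation over scales.}
Suppose that $\rho\in\ell^2(\Z^4)$. For $r\ge2$, the Cauchy--Schwarz inequality gives $m\le C\|\rho\|_2\sqrt{\log r}$. By~\eqref{eq:ms}, the numbers
\[
a_k=4^{-k}\sum_{x\in\Lambda_{2^k}}\rho(x)
\]
then satisfy $a_k\ge c/\sqrt k$ for all large $k$, so $\sum_ka_k^2=\infty$.

On the other hand, let $b_j$ be the $\ell^2$ norm of $\rho$ on $\Lambda_{2^j}\setminus\Lambda_{2^{j-1}}$, and on $\Lambda_1$ when $j=0$. The Cauchy--Schwarz inequality gives $a_k\le C\sum_{j\le k}4^{j-k}b_j$. By Young's inequality, $\sum_ka_k^2\le C\|\rho\|_2^2<\infty$, a contradiction.
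\end{proof}

Lemmas~\ref{lem:UB} and~\ref{lem:LB} contradict each other. The sequence of models assumed in Section~\ref{sec:limit} therefore does not exist. This proves Proposition~\ref{pro:key}, and with it Theorem~\ref{thm:main}.

\appendix
\section{Two-point function estimates}\label{app}

Here we prove Lemma~\ref{lem:G}. Its pointwise bounds are classical~\cite{Fro,Sok}. Its last bound is a version of the sliding-scale infrared bound of~\cite{ADC}. That result is stated there for one component, so we give the argument in our setting.

Let $\hat G(p)=\sum_xG(x)e^{ip\cdot x}$ for $p\in[-\pi,\pi]^4$. We use three standard facts about subcritical nearest-neighbor models with one or two components; see~\cite{Fro,FFS}.
\begin{itemize}
\item The infrared bound~\cite{FSS}: $0\le\hat G(p)\le C|p|^{-2}$, with $C$ independent of the single-spin measure.
\item The Messager--Miracle-Sol\'e inequality~\cite{MMS,Heg}: $G(x)\le G(y)$ whenever $\|y\|_1\le|x|$.
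\item Reflection positivity with respect to the hyperplanes $\{x_i=0\}$, $\{x_i=\frac12\}$ and $\{x_i=x_j\}$. It holds in symmetric boxes with free boundary condition, and hence in the limit.
\end{itemize}

\subsection*{Pointwise bounds}
Let $F_R(x)=\prod_i(1-|x_i|/R)_+$. Its Fourier transform is the Fej\'er kernel, which satisfies $0\le\hat F_R\le R^4$, $\int\hat F_R=(2\pi)^4$, and $\hat F_R(q)\ge cR^4$ for $\|q\|_1\le1/R$. Splitting the integral at $|p|=1/R$ gives $\int\hat F_R(p)|p|^{-2}\dd p\le CR^2$. By Parseval's identity,
\begin{equation}\label{eq:Fejer}
c\min_{\|q\|_1\le1/R}\hat G(q)\le\chi_R\le C\int\hat G(p)\hat F_{2R}(p)\,\dd p .
\end{equation}
The infrared bound now gives $\chi_R\le CR^2$, and in particular $G(0)\le C$. Averaging the Messager--Miracle-Sol\'e inequality over $y$ gives $G(x)\le C\chi_{|x|}|x|^{-4}$.

\subsection*{Monotonicity along the axes}
Fix $p_2,p_3,p_4$, and let $g(k)$ be the Fourier transform of $G(k,\cdot)$ in the last three coordinates. By reflection positivity, the matrices $(g(k+l))_{k,l\ge0}$ and $(g(k+l+1))_{k,l\ge0}$ are positive semidefinite. Since $g$ is summable, $g(k)=\int_{[0,1)}t^{|k|}\mu(\dd t)$ for some positive measure $\mu$. Thus
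\[
\hat G(p)=\int\frac{1-t^2}{(1-t)^2+2t(1-\cos p_1)}\,\mu(\dd t).
\]
As functions of $|p_1|$, $\hat G(p)$ is therefore nonincreasing and $(1-\cos p_1)\hat G(p)$ is nondecreasing. The same holds for the other coordinates. With $S_R=\hat G(1/R,0,0,0)$, we get
\begin{equation}\label{eq:axis}
\hat G(p)\le\hat G(|p|,0,0,0)\le C\bigl(1+R^{-2}|p|^{-2}\bigr)S_R .
\end{equation}

\subsection*{Monotonicity along the diagonals}
Fix $u,p_3,p_4$, and now let
\[
g(k)=\sum_{x:\,x_1-x_2=k}G(x)\,e^{i(u(x_1+x_2)+p_3x_3+p_4x_4)} .
\]
Reflection positivity with respect to $\{x_1=x_2\}$ gives $g(k)=\int_{(-1,1)}t^{|k|}\mu(\dd t)$ for a positive measure $\mu$. For $p=(u+v,u-v,p_3,p_4)$, it follows that
\[
\tfrac12\bigl(\hat G(p)+\hat G(p+(\pi,-\pi,0,0))\bigr)=\sum_{k\in\Z}g(2k)e^{2ikv}
\]
is nonincreasing in $|v|\in[0,\pi/2]$. When $\|p\|_1\le1$, the second term on the left lies between $0$ and $C$ by the infrared bound. So if $q$ has nonnegative coordinates and $\|q\|_1\le1$, then
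\[
\hat G(q)\ge\hat G(q_1+q_2,0,q_3,q_4)-C .
\]
Applying this three times, with permutations of the coordinates, gives $\hat G(q)\ge S_R-C$ whenever $\|q\|_1\le1/R$.

\subsection*{Comparison of scales}
The last estimate and the lower bound in~\eqref{eq:Fejer} yield $S_R\le C(1+\chi_R)$. Inserting~\eqref{eq:axis} into the upper bound in~\eqref{eq:Fejer} at a scale $R'\ge R$, we obtain
\[
\chi_{R'}\le C\bigl(1+R'^2/R^2\bigr)S_R\le C\,(R'/R)^2\,(1+\chi_R).
\]
This completes the proof of Lemma~\ref{lem:G}.

\end{document}
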